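\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\makeatletter
\newcommand{\newreptheorem}[2]{
  \newtheorem*{rep@#1}{\rep@title}
  \newenvironment{rep#1}[1]{
    \def\rep@title{#2 \ref*{##1}}\begin{rep@#1}}
  {\end{rep@#1}}}
\makeatother

\newtheorem{thm}{Theorem}[section]
\newreptheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newreptheorem{cor}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assume}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\avg}{\mathbb{E}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\pmp}{p{$.$}m{$.$}p{$.$}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
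\newcommand{\cost}{\mathcal{C}}
\newcommand{\costsup}{\mathcal{C}_{\mathrm{sup}}}
\newcommand{\rh}{h^{\mathrm{Rok}}}
\newcommand{\meash}{h^{\Sigma}_{\mathrm{meas}}}
\newcommand{\toph}{h^{\Sigma}_{\mathrm{top}}}
\newcommand{\bb}{\beta^1_{(2)}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Img}{\mathrm{Im}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{$\ell^2$-Betti numbers as Rokhlin entropies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaboriau and Seward bounded the entropy of the Ornstein--Weiss factor $K^G/K$ from below by the first $\ell^2$-Betti number and from above by the cost, and asked whether these two invariants might be special cases of entropy. We prove that the first $\ell^2$-Betti number is one. For every infinite finitely generated group $G$, sofic or not, the factor with $K=\Z/N\Z$ has Rokhlin entropy at most $(1+\bb(G)+o(1))\log N$, and the error is bounded when $G$ is finitely presented. For sofic groups, and for sofic equivalence relations of finite cost, the normalized entropy converges to $1+\bb$. In particular, the upper bound by cost is strict for the recently announced group without fixed price. We also show that, in every degree, $\ell^2$-Betti numbers give the exact asymptotic failure of the Yuzvinsky addition formula. The proofs rest on a sampling theorem for stationary solutions of linear equations.
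\end{abstract}
\maketitle

\section{Introduction}

There are two ways of extending Kolmogorov--Sinai entropy to probability measure preserving (\pmp) actions of non-amenable groups. Sofic entropy, due to Bowen \cite{B10} and to Kerr and Li \cite{KL11}, counts finite models of an action. Rokhlin entropy, developed by Seward \cite{S19a}, is the least Shannon entropy needed to generate the action. The first is at most the second. To bound Rokhlin entropy from above one has to produce a generating partition, and counting finite models does not do this.

Both notions can increase under factor maps. The basic example goes back to Ornstein and Weiss \cite{OW87}: if $K$ is a finite abelian group, then dividing the Bernoulli shift $K^G$ by the constant functions multiplies its entropy by $r$ when $G$ is free of rank $r$. Gaboriau and Seward studied this quotient, with its Haar measure, for general groups. They proved \cite[Theorems 9.3 and 9.4]{GS} that if $G$ is infinite and finitely generated, with sofic approximation $\Sigma$, and $\KK$ is a finite field, then
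\begin{equation}\label{eqn:GS}
1+\bb(G)\ \leq\ \frac{\meash(G\acts \KK^G/\KK)}{\log|\KK|}\ \leq\ \frac{\rh(G\acts \KK^G/\KK)}{\log|\KK|}\ \leq\ \costsup(G).
\end{equation}
Here $\bb(G)$ is the first $\ell^2$-Betti number and $\costsup(G)$ is the supremum of the costs of the free \pmp\ actions. The last inequality does not need soficity. Their paper closes by proposing analogous inequalities for equivalence relations, and by asking whether all of them are equalities, so that cost and the first $\ell^2$-Betti number would be instances of entropy \cite[\S 10]{GS}.

At that time the two ends of \eqref{eqn:GS} were not known to differ for any group. A recent preprint of OpenAI \cite{OAI} constructs a finitely generated group which has free actions of cost arbitrarily close to $1$, and hence $\bb=0$, but whose Bernoulli action has cost greater than $1$. So one must ask which end of \eqref{eqn:GS} the entropy follows. In this paper we show that it follows the $\ell^2$-Betti number.

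\medskip
Our first result replaces the cost by $1+\bb(G)$ in the upper bound. We write $d(K)$ for the least number of generators of $K$, and $|t|$ for the length of a word $t$. Compact groups carry their Haar probability measures unless another measure is named.

\begin{repthm}{thm:upper}[Rokhlin entropy and the first $\ell^2$-Betti number]
Let $G$ be an infinite finitely generated group, not necessarily sofic. For every $\epsilon>0$ there is a constant $C$ such that, for all finite abelian groups $K$,
$$\rh(G\acts K^G/K)\leq \bigl(1+\bb(G)+\epsilon\bigr)\log|K|+C\,d(K).$$
If $G=\langle S\mid T\rangle$ is finitely presented, this holds with $\epsilon=0$ and $C=\sum_{t\in T}\log|t|$.
\end{repthm}

For sofic groups this meets the lower bound.

\begin{repcor}{cor:sofic}
Let $G$ be an infinite finitely generated sofic group. Then
$$\lim_{N\to\infty}\frac{\rh\bigl(G\acts (\Z/N\Z)^G/(\Z/N\Z)\bigr)}{\log N}=1+\bb(G).$$
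Moreover, both middle terms of \eqref{eqn:GS} converge to $1+\bb(G)$ as the characteristic of $\KK$ tends to infinity, uniformly in $\Sigma$.
\end{repcor}

On the other hand, whenever $\costsup(G)>1+\bb(G)$, as for the group of \cite{OAI}, Theorem \ref{thm:upper} shows that the last inequality in \eqref{eqn:GS} is strict for all fields of large characteristic.

\medskip
The natural setting for cost and $\ell^2$-Betti numbers is that of \pmp\ equivalence relations \cite{G00,G02}. For such a relation $R$ on $(X,\mu)$, Gaboriau and Seward introduced the extension $Y_K\to X$ whose fiber over $x$ is $K^{[x]}/K$, where $[x]$ is the class of $x$. Its relative Rokhlin entropy depends only on $R$ and $K$. The next theorem expresses $\bb(R)$ through these entropies alone.

\begin{repthm}{thm:relation}[The first $\ell^2$-Betti number is an entropy]
Let $R$ be an ergodic aperiodic \pmp\ equivalence relation of finite cost. Then
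$$\limsup_{N\to\infty}\frac{\rh(Y_{\Z/N\Z}\mid X)}{\log N}\leq 1+\bb(R).$$
If $R$ is sofic, then
$$1+\bb(R)=\inf_{K}\frac{\rh(Y_K\mid X)}{\log|K|}=\lim_{N\to\infty}\frac{\rh(Y_{\Z/N\Z}\mid X)}{\log N},$$
where $K$ ranges over the non-trivial finite abelian groups.
\end{repthm}

The upper bounds are cases of one estimate, which holds for any integral system of linear equations and is not restricted to Haar measure. For $M\in\mathrm{Mat}_{r\times s}(\Z[G])$, let $M^K:(K^r)^G\to(K^s)^G$ and $M^{(2)}:\ell^2(G)^r\to\ell^2(G)^s$ be the maps given by right convolution. Let $\|M_j\|$ be the maximum of $1$ and the sum of the absolute values of all the coefficients in column $j$.

\begin{repthm}{thm:subshift}[Rokhlin entropy and von Neumann dimension]
Let $G$ be a countably infinite group, let $M\in\mathrm{Mat}_{r\times s}(\Z[G])$, and let $K$ be a finite abelian group. Every essentially free ergodic invariant probability measure $\nu$ on $\ker(M^K)$ satisfies
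$$\rh\bigl(G\acts(\ker(M^K),\nu)\bigr)\leq \dim_G\ker(M^{(2)})\cdot\log|K|+d(K)\sum_{j=1}^s\log\|M_j\|.$$
\end{repthm}

A second theme of \cite{GS} is that $\ell^2$-Betti numbers bound from below the failure of the Yuzvinsky addition formula for coboundary maps. Theorem \ref{thm:subshift} shows that they account for all of the failure, to leading order.

\begin{repthm}{thm:yuz}[The defect in the Yuzvinsky formula]
Let $n\geq1$, and let $G$ be an infinite sofic group acting freely and cocompactly on an $n$-connected simplicial complex $L$. There is a constant $C$ such that, for every finite field $\KK$ of characteristic $p$, the coboundary map $\delta^n:C^{n-1}(L,\KK)\to C^n(L,\KK)$ satisfies
$$0\leq\frac{\rh(\ker\delta^n)+\rh(\Img\,\delta^n)-\rh(C^{n-1}(L,\KK))}{\log|\KK|}-\beta^n_{(2)}(G)\leq\frac{C}{\log p}.$$
\end{repthm}

\medskip
We describe the method for $K^G/K$ with $K=\Z/N\Z$. A point of this space is a $K$-valued cocycle on the Cayley graph. The partition used in \cite{GS} records the cocycle on a connected graphing, and the remaining values are found by adding along paths. This is why cost appears. We instead lift the values to real numbers in $[0,1)$. The sum of the lifts around a relator is an integer whose range does not depend on $N$, so these sums can be recorded cheaply. What is left is a stationary real process solving known linear equations. The sampling theorem of \S\ref{sec:sample} recovers such a process, as an $L^2$-limit, from its values on a set of edges whose measure is close to the von Neumann dimension of the space of $\ell^2$ solutions. This set of edges need not be connected.

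\begin{rem}
Several ingredients have earlier sources. Lifting an algebraic action to the reals and recording integer carries is the device behind the symbolic covers of Einsiedler and Schmidt \cite{ES97}. The random sampling in \S\ref{sec:sample} is Maurey's empirical method \cite{P81}. Lemma \ref{lem:basis} is an elementary substitute for the spanning property of determinantal processes \cite{Ly03}, and the idea of adding a sparse random set to such a spanning set is that of the Gaboriau--Lyons question on the free uniform spanning forest. The passage through a small free factor is taken from \cite{GS}. A different link between Rokhlin entropy and the regular representation is due to Seward \cite{S23}.

On the side of finite models, Hayes \cite{H17} and Li and Liang \cite{LL19} identified sofic mean dimensions of algebraic actions with von Neumann ranks. The statement about sofic entropy in Corollary \ref{cor:sofic} could also be deduced from the standard exponential bound on the torsion in the homology of finite complexes. What is new here is the construction of generating partitions, which uses no finite models.
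\end{rem}

\begin{rem}
We do not settle whether $\cost(G)=1+\bb(G)$ for every infinite group, where $\cost(G)$ is the infimum of the costs of the free actions. This is known, for example, for Kazhdan groups \cite{HP20}, one-relator groups \cite{PW26} and few-relator random groups \cite{DS26}, and it remains open in general. Our results are its counterpart for entropy. The difference between the two is discussed in \S\ref{sec:disc}.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Extensions.} Let $R$ be a \pmp\ countable Borel equivalence relation on a standard probability space $(X,\mu)$. An \emph{extension} of $R$ is a \pmp\ equivalence relation on a space $(Y,\nu)$, together with a measure preserving map $\pi:Y\to X$ sending each class bijectively onto an $R$-class. For instance, a factor map onto an essentially free action gives an extension.

Write $Y_x=\pi^{-1}(x)$ and $\nu=\int\nu_x\,d\mu(x)$. For $y\in Y_x$ and $x'\in[x]$, let $y_{x'}$ be the point over $x'$ in the class of $y$. For almost every $x$, the map $y\mapsto y_{x'}$ carries $\nu_x$ to $\nu_{x'}$. A function $\alpha$ on $Y$ thus gives functions $\alpha_{x'}(y)=\alpha(y_{x'})$ on $Y_x$, one for each $x'\in[x]$.

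\vspace{3mm}
\noindent\emph{Rokhlin entropy.} A countable-valued Borel function $\alpha$ on $Y$ is \emph{generating over $X$} if, for almost every $x$, the functions $\alpha_{x'}$, $x'\in[x]$, generate the Borel $\sigma$-algebra of $Y_x$ modulo $\nu_x$. If $R$ is induced by an action of a countable group, that action lifts to $Y$, and the condition says that $\pi$ and the translates of $\alpha$ generate the Borel $\sigma$-algebra of $Y$ modulo $\nu$. With $\sH$ denoting Shannon entropy, put
$$\sH(\alpha\mid X)=\int\sH_{\nu_x}(\alpha)\,d\mu(x),\qquad \rh(Y\mid X)=\inf_\alpha\sH(\alpha\mid X),$$
the infimum being over the functions which are generating over $X$. For ergodic $Y$ this is the relative Rokhlin entropy of \cite{S19a}.

The Rokhlin entropy $\rh(G\acts Y)$ of an action is the infimum, over the generating functions, of their entropy conditioned on the invariant sets. It is zero for trivial actions, and it is at least the sofic entropy \cite{B10}. We use the following two results.

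\begin{thm}[Seward--Tucker-Drob \cite{ST16}; Seward \cite{S19a}]\label{thm:small}
Let $G\acts(Y,\nu)$ be an essentially free ergodic \pmp\ action of a countably infinite group.
\begin{enumerate}
\item[\rm(i)] For every $\epsilon>0$ there is an essentially free factor $X$ with $\rh(G\acts X)<\epsilon$.
\item[\rm(ii)] Every such factor satisfies $\rh(G\acts Y)\leq\rh(G\acts X)+\rh(Y\mid X)$.
\end{enumerate}
\end{thm}

\noindent\emph{Dimension.} Fix $r\geq1$. Let $E=X\times\{1,\dots,r\}$, let $m$ be the product of $\mu$ with counting measure, and let $E_x=[x]\times\{1,\dots,r\}$. We consider measurable fields of uniformly bounded operators $A_x$ on the real Hilbert spaces $\ell^2(E_x)$ which depend only on the class $[x]$. Such a field has matrix entries $A(e,f)$ and trace $\tr(A)=\int_EA(e,e)\,dm(e)$.

A field $H$ of closed subspaces, with orthogonal projection $P$, has dimension $\dim H=\tr(P)$. This dimension is faithful, is continuous along decreasing sequences, and satisfies the rank-nullity theorem \cite{G02}. The Cauchy--Schwarz inequality for the trace gives, for a non-zero positive operator $A$,
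\begin{equation}\label{eqn:CS}
\dim\overline{\Img}(A)\geq\frac{\tr(A)^2}{\tr(A^2)}.
\end{equation}
For Borel $F\subseteq E$ we write $H^F$ for the field of vectors in $H$ which vanish on $F$.

\vspace{3mm}
\noindent\emph{Equations.} An \emph{equation} is a Borel assignment $a:x\mapsto a_x$ of finitely supported functions $a_x:E_x\to\Z$ whose $\ell^1$-norms are bounded. Let $\|a\|$ be the least positive integer bounding these norms. A countable set $\cA$ of equations has the field of \emph{$\ell^2$ solutions}
$$H(\cA)_x=\{v\in\ell^2(E_x):\langle a_{x'},v\rangle=0\text{ for all }a\in\cA,\ x'\in[x]\}.$$
We put $\dim\cA=\dim H(\cA)$. By continuity, $\dim\cA$ is the infimum of $\dim\cA_0$ over the finite subsets $\cA_0\subseteq\cA$.

Let $Y$ be an extension of $R$, let $K$ be an abelian group, and let $w:Y\to K^r$. For $e=(x',i)\in E_x$ we define functions on $Y_x$ by
$$w_e(y)=w(y_{x'})(i),\qquad\langle a_{x'},w\rangle=\sum_{f\in E_x}a_{x'}(f)\,w_f.$$
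We say that $w$ \emph{solves} $\cA$ if $\langle a_x,w\rangle=0$ almost everywhere for each $a\in\cA$.

\vspace{3mm}
\noindent\emph{The first $\ell^2$-Betti number.} Suppose that $R$ is aperiodic and is induced by an action of the free group on $s_1,\dots,s_r$. View $(x,i)\in E$ as an edge from $x$ to $s_i\cdot x$. For a word $t$, let $a^t_x$ be the signed count of the edges on the path from $x$ spelled by $t$ if this path is closed, and let $a^t_x=0$ otherwise. The $\ell^2$ solutions of these equations are the square-summable cocycles on the graph, and
\begin{equation}\label{eqn:betti}
\dim\{a^t:t\text{ a word}\}=1+\bb(R);
\end{equation}
see \cite{G02,G05}. In the same way, the square-summable cocycles on a Cayley graph of an infinite finitely generated group $G$ have $G$-dimension $1+\bb(G)$. If $R$ comes from a free action of $G$, then $\bb(R)=\bb(G)$ \cite{G02}.

\vspace{3mm}
\noindent\emph{Sofic equivalence relations.} We keep the action of the free group. If $R$ is sofic in the sense of Elek and Lippner \cite{EL10}, then it has the following property, which is all that we use. For every finite-valued Borel function $\lambda$ on $X$, there are actions of the free group on finite sets $D_n$, and labelings $\lambda_n$ of $D_n$, such that for each radius the labeled ball around a uniform point of $D_n$ converges in distribution to the labeled ball around a $\mu$-random point of $X$. The orbit relation of a Bernoulli shift of a sofic group is sofic \cite{EL10}.

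\section{A sampling theorem}\label{sec:sample}

\begin{assume}
In this section and the next, $R$ is any \pmp\ countable Borel equivalence relation on $(X,\mu)$, and $E$ and $m$ are as in \S\ref{sec:prelim}.
\end{assume}

In finite dimensions, the vectors of a $d$-dimensional subspace are determined by $d$ suitable coordinates. We begin with the measured form of this fact.

\begin{lem}\label{lem:basis}
Let $H$ be a field of closed subspaces of the spaces $\ell^2(E_x)$, and let $\epsilon>0$. There is a Borel set $F\subseteq E$ with $m(F)\leq(1+\epsilon)\dim H$ and $H^F=0$.
\end{lem}

\begin{proof}
\noindent\underline{Claim:} Let $J$ be a non-zero field of subspaces, with projection $P$. There is a set $F\subseteq\{e:P(e,e)>0\}$ of positive measure such that
$$\dim J^F\leq\dim J-\frac{m(F)}{1+\epsilon}.$$

\noindent\emph{Proof of Claim:} Take $\eta>0$ with $(1+\eta)^2+\eta\leq1+\epsilon$. Take $c>0$ such that
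$$B=\{e\in E:c\leq P(e,e)\leq(1+\eta)c\}$$
has positive measure. Let $(\cP_n)$ be an increasing sequence of finite Borel partitions of $B$ which separates points, and let $\cP_n(e)$ be the piece containing $e$. Since $\sum_fP(e,f)^2=P(e,e)\leq1$, dominated convergence gives
$$\lim_{n\to\infty}\int_B\ \sum_{f\in\cP_n(e)\setminus\{e\}}P(e,f)^2\,dm(e)=0.$$
For large $n$ the integral is less than $\eta c^2m(B)$. Some piece $F\in\cP_n$ of positive measure therefore satisfies
$$\int_F\ \sum_{f\in F\setminus\{e\}}P(e,f)^2\,dm(e)\leq\eta c^2m(F).$$
The positive operator $A=1_FP1_F$ has $\tr(A)\geq c\,m(F)$ and $\tr(A^2)\leq(1+\epsilon)c^2m(F)$. By \eqref{eqn:CS}, the closure of its image has dimension at least $m(F)/(1+\epsilon)$. This image lies in the image of the restriction map $J\to\ell^2(F)$, whose kernel is $J^F$. The claim follows from rank-nullity. $\blacksquare$

\medskip
Consider the Borel sets $F$ which satisfy
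$$\dim H^F+\frac{m(F)}{1+\epsilon}\leq\dim H.$$
The empty set is one of them, and the condition passes to countable increasing unions. So there is such a set $F$ which is maximal modulo null sets. If $H^F\neq0$, apply the claim to $J=H^F$. The set $F'$ it provides is disjoint from $F$, because the projection onto $H^F$ has zero diagonal on $F$. Then $F\cup F'$ also satisfies the condition, which contradicts maximality. Hence $H^F=0$, and the bound on $m(F)$ follows from the condition.
\end{proof}

The lemma concerns square-summable solutions, while a typical sample of a stationary process is not square-summable. The next theorem shows that a further set of arbitrarily small measure makes up the difference.

Let $(Y,\nu)$ be an extension of $R$, let $u:Y\to[0,1]^r$ be Borel, and let $\cA$ be a countable set of equations. We do not assume that $u$ solves $\cA$. For Borel $F\subseteq E$, let $V_x(F)$ be the closed linear span in $L^2(Y_x,\nu_x)$ of the functions
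$$u_f\quad(f\in F\cap E_x)\qquad\text{and}\qquad\langle a_{x'},u\rangle\quad(a\in\cA,\ x'\in[x]).$$

\begin{thm}[Sampling]\label{thm:sample}
For every $\epsilon>0$ there is a Borel set $F\subseteq E$ with $m(F)\leq\dim\cA+\epsilon$ such that, for almost every $x$, we have $u_e\in V_x(F)$ for all $e\in E_x$.
\end{thm}

\begin{proof}
For $e\in E_x$, let $\rho(e,F)$ be the squared distance from $u_e$ to $V_x(F)$. The maps $y\mapsto y_{x'}$ preserve the fiber measures, so this number does not depend on the choice of $x$ in its class. It is at most $1$, and it decreases as $F$ increases. We must find $F$ with $\rho(e,F)=0$ for almost every $e$.

By Lemma \ref{lem:basis}, there is $F_0$ with $m(F_0)\leq\dim\cA+\epsilon/2$ and $H(\cA)^{F_0}=0$. The latter says that, for almost every $x$, the vectors $\delta_f$ with $f\in F_0\cap E_x$, together with the vectors $a_{x'}$, span a dense subspace of $\ell^2(E_x)$.

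\medskip
\noindent\underline{Claim:} For every $0<q<1$ there is a Borel set $D\subseteq E$ with
$$m(D)+\int_E\rho(e,F_0\cup D)\,dm(e)\leq3rq.$$

\noindent\emph{Proof of Claim:} For almost every $e$ there is a finite rational combination $b_e$ of the spanning vectors such that $\theta_e=\delta_e-b_e$ has $\|\theta_e\|_2\leq q$. There are only countably many such combinations in each class, so the Lusin--Novikov theorem lets us choose $b_e$ in a Borel way. The vector $\theta_e$ is finitely supported, and
\begin{equation}\label{eqn:theta}
u_e-\sum_f\theta_e(f)\,u_f=\sum_fb_e(f)\,u_f\in V_x(F_0).
\end{equation}

Choose a finite Borel partition $\cP$ of $E$ so fine that, for all $e$ outside a set $B$ with $m(B)\leq q$, the points in the support of $\theta_e$ lie in distinct pieces. Form a random set $D$ by keeping each piece of $\cP$ independently with probability $q$. The function $q^{-1}\sum_f\theta_e(f)1_D(f)u_f$ belongs to $V_x(F_0\cup D)$. So \eqref{eqn:theta} gives
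$$\rho(e,F_0\cup D)\leq\Bigl\|\sum_f\theta_e(f)\bigl(1-q^{-1}1_D(f)\bigr)u_f\Bigr\|_2^2.$$
For $e\notin B$, the random variables $1-q^{-1}1_D(f)$ which occur here are independent, with mean $0$ and variance $(1-q)/q$. The cross terms vanish on averaging, whatever the correlations of the $u_f$ may be, and we obtain
$$\avg\,\rho(e,F_0\cup D)\leq\frac{1-q}{q}\sum_f\theta_e(f)^2\|u_f\|_2^2\leq q.$$
Also $\avg\,m(D)=rq$. The quantity in the claim thus has expectation at most $rq+rq+m(B)\leq3rq$, and some value of $D$ satisfies the bound. $\blacksquare$

\medskip
Apply the claim to numbers $q_n>0$ with $3r\sum_nq_n\leq\epsilon/2$, obtaining sets $D_n$. The set $F=F_0\cup\bigcup_nD_n$ has measure at most $\dim\cA+\epsilon$, and $\int\rho(e,F)\,dm(e)\leq3rq_n$ for every $n$. So $\rho(e,F)=0$ almost everywhere.
\end{proof}

\section{Rokhlin entropy of algebraic subshifts}\label{sec:subshift}

We now turn the sampling theorem into a generating partition.

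\begin{prop}\label{prop:code}
Let $\cA$ be a finite set of equations and let $K$ be a finite abelian group. Let $(Y,\nu)$ be an extension of $R$, and suppose that $w:Y\to K^r$ is generating over $X$ and solves $\cA$. Then
$$\rh(Y\mid X)\leq\dim\cA\cdot\log|K|+d(K)\sum_{a\in\cA}\log\|a\|.$$
\end{prop}

\begin{proof}
Write $K=\bigoplus_{j=1}^k(N_j^{-1}\Z)/\Z$ with $k=d(K)$. Lift the $j$-th component of $w$ to a real-valued function
$$u^j:Y\to\{0,1/N_j,\dots,1-1/N_j\}^r.$$
For $a\in\cA$ and $y\in Y_x$, put $z^j_a(y)=\langle a_x,u^j\rangle(y)$. This is an integer, since $w$ solves $\cA$. On the fiber $Y_x$ it lies in an interval of length at most $\|a\|(1-1/N_j)<\|a\|$. So it takes at most $\|a\|$ values there.

Fix $\epsilon>0$, and let $F^j$ be the set which Theorem \ref{thm:sample} provides for $u^j$. Let $\alpha(y)$ be the following list of data:
\begin{enumerate}
\item[\rm(i)] the integers $z^j_a(y)$, for $1\leq j\leq k$ and $a\in\cA$;
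\item[\rm(ii)] the numbers $1_{F^j}(\pi(y),i)\cdot u^j(y)(i)$, for $1\leq j\leq k$ and $1\leq i\leq r$.
\end{enumerate}
On $Y_x$, the entry of type (ii) with indices $i,j$ takes at most $N_j$ values if $(x,i)\in F^j$, and is zero otherwise. Subadditivity of Shannon entropy gives
\begin{align*}
\sH(\alpha\mid X)&\leq k\sum_{a\in\cA}\log\|a\|+\sum_{j=1}^km(F^j)\log N_j\\
&\leq k\sum_{a\in\cA}\log\|a\|+(\dim\cA+\epsilon)\log|K|.
\end{align*}

It remains to see that $\alpha$ is generating over $X$. Fix a typical $x$, and let $\mathcal{F}$ be the $\nu_x$-completion of the $\sigma$-algebra generated by the functions $\alpha_{x'}$, $x'\in[x]$. By (i), every $\langle a_{x'},u^j\rangle$ is $\mathcal{F}$-measurable. By (ii), so is $u^j_f$ for every $f\in F^j\cap E_x$. Theorem \ref{thm:sample} expresses each $u^j_e$, $e\in E_x$, as an $L^2$-limit of linear combinations of these functions. Hence each $w_e$ is $\mathcal{F}$-measurable. Since $w$ is generating over $X$, so is $\alpha$. As $\epsilon$ was arbitrary, the proposition follows.
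\end{proof}

For group actions, a free factor of small entropy serves as the base $X$. We use the shift $(g\cdot y)(h)=y(g^{-1}h)$. If $M$ has entries $\sum_hm^h_{i,j}\,h$, then right convolution by $M$ is given by
$$M^K(y)(g)(j)=\sum_{i,h}m^h_{i,j}\,y(gh^{-1})(i).$$

\begin{thm}[Rokhlin entropy and von Neumann dimension]\label{thm:subshift}
Let $G$ be a countably infinite group, let $M\in\mathrm{Mat}_{r\times s}(\Z[G])$, and let $K$ be a finite abelian group. Every essentially free ergodic invariant probability measure $\nu$ on $\ker(M^K)$ satisfies
$$\rh\bigl(G\acts(\ker(M^K),\nu)\bigr)\leq \dim_G\ker(M^{(2)})\cdot\log|K|+d(K)\sum_{j=1}^s\log\|M_j\|.$$
\end{thm}

\begin{proof}
Put $Y=\ker(M^K)$ and fix $\epsilon>0$. Let $X$ be a factor as in Theorem \ref{thm:small}(i), with orbit relation $R$. Consider the set $\cA$ of equations
$$a^j_x=\sum_{i,h}m^h_{i,j}\,\delta_{(h\cdot x,\,i)},\qquad1\leq j\leq s.$$
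They satisfy $\|a^j\|\leq\|M_j\|$. The function $w(y)=y(1_G)$ is generating, and it solves $\cA$ because $\langle a^j_x,w\rangle(y)=M^K(y)(1_G)(j)=0$.

As the action on $X$ is free, the map $g\mapsto g^{-1}\cdot x$ identifies $G$ with $[x]$. This identifies $H(\cA)_x$ with $\ker(M^{(2)})$, and so $\dim\cA=\dim_G\ker(M^{(2)})$. Proposition \ref{prop:code} now bounds $\rh(Y\mid X)$ by the right-hand side of the stated inequality. By Theorem \ref{thm:small}(ii), $\rh(G\acts Y)$ exceeds $\rh(Y\mid X)$ by at most $\epsilon$.
\end{proof}

\section{The Ornstein--Weiss factors and the first \texorpdfstring{$\ell^2$}{L2}-Betti number}\label{sec:OW}

We treat groups first.

\begin{thm}[Rokhlin entropy and the first $\ell^2$-Betti number]\label{thm:upper}
Let $G$ be an infinite finitely generated group, not necessarily sofic. For every $\epsilon>0$ there is a constant $C$ such that, for all finite abelian groups $K$,
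$$\rh(G\acts K^G/K)\leq \bigl(1+\bb(G)+\epsilon\bigr)\log|K|+C\,d(K).$$
If $G=\langle S\mid T\rangle$ is finitely presented, this holds with $\epsilon=0$ and $C=\sum_{t\in T}\log|t|$.
\end{thm}

\begin{proof}
Fix a presentation $\langle S\mid T\rangle$ in which $S$ is finite and the relators are non-empty words. For $t\in T$, summing a function on the edges of the Cayley graph around the loops spelled by $t$ is right convolution by a column over $\Z[G]$ of norm at most $|t|$. For finite $T_0\subseteq T$, let $M$ be the matrix formed by the columns with $t\in T_0$.

The loops spelled by the relators generate all cycles. So, as $T_0$ increases to $T$, the space $\ker(M^{(2)})$ decreases to the space of square-summable cocycles, which has dimension $1+\bb(G)$. Choose $T_0$ so that $\dim_G\ker(M^{(2)})\leq1+\bb(G)+\epsilon$. If $T$ is finite, take $T_0=T$ and $\epsilon=0$. This choice does not involve $K$.

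We may assume that $K$ is non-trivial. The map sending $\phi\in K^G$ to its gradient $(g,s)\mapsto\phi(gs)-\phi(g)$ embeds $K^G/K$ equivariantly in $\ker(M^K)$. The Haar measure of $K^G/K$ is ergodic, being a factor of a Bernoulli measure, and it is essentially free by \cite[Lemma 9.2]{GS}. Theorem \ref{thm:subshift} gives the result with $C=\sum_{t\in T_0}\log|t|$.
\end{proof}

\begin{assume}
For the rest of this section, $R$ is ergodic and aperiodic and has finite cost. It then has a finite graphing \cite{G00}, whose partial isomorphisms extend to elements of the full group by ergodicity. So we may fix an action of the free group on $s_1,\dots,s_r$ which induces $R$.
\end{assume}

Let $Y_K$ be the space of pairs $(x,\phi+K)$ with $x\in X$ and $\phi\in K^{[x]}$, with Haar measure on each fiber. It is an extension of $R$, the class of $(x,\phi+K)$ consisting of the pairs $(x',\phi+K)$ with $x'\in[x]$. It is ergodic, as it is a factor of a Bernoulli extension of $R$. The gradient
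$$w(x,\phi+K)(i)=\phi(s_i\cdot x)-\phi(x)$$
is generating over $X$ and solves all the equations $a^t$ of \eqref{eqn:betti}. We write $\cA_\ell=\{a^t:|t|\leq\ell\}$.

The next proposition is the form, for Rokhlin entropy, of the lower bound proposed in \cite[\S 10]{GS}. As in the case of groups, it comes from L\"uck's approximation argument \cite{L94}, which we include.

\begin{prop}\label{prop:lower}
If $R$ is sofic, then $\rh(Y_K\mid X)\geq(1+\bb(R))\log|K|$ for every finite abelian group $K$.
\end{prop}

\begin{proof}
Let $\alpha$ be generating over $X$, and let $0<\epsilon<1/2$. We first replace $\alpha$ by a local rule. By martingale convergence, there are a finite-valued coarsening $\alpha_0$ of $\alpha$, a finite-valued function $\lambda$ on $X$, and an integer $k_1$ such that $w(y)$ equals a fixed function of
\begin{equation}\label{eqn:decode}
\lambda(\pi(y))\quad\text{and}\quad\bigl(\alpha_0(t\cdot y)\bigr)_{|t|\leq k_1}
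\end{equation}
outside a set of measure less than $\epsilon$. Refining $\lambda$, we may also assume that $\sH(\alpha_0\mid\lambda\circ\pi)<\sH(\alpha\mid X)+\epsilon$.

Since $w$ is generating over $X$, we can approximate $\alpha_0$ in measure, after refining $\lambda$ again, by a function of a ball of some radius $k_2$ with its vertices labeled by $\lambda$ and its edges labeled by $w$. The two strict inequalities above survive a close enough approximation. So we may assume that $\alpha_0$ is itself such a function. Put $k=k_1+k_2+1$ and $\ell=2k+1$.

Let $(D_n,\lambda_n)$ be finite models for $(X,\lambda)$. Let $Z_n$ be the group of $K$-valued functions on the edge set $D_n\times\{1,\dots,r\}$ whose signed sum around every closed path of length at most $\ell$ is zero.

\medskip
\noindent\underline{Claim:} $\displaystyle\limsup_{n\to\infty}\frac{\log|Z_n|}{|D_n|}\leq\sH(\alpha\mid X)+\epsilon+\sH(\epsilon,1-\epsilon)+\epsilon r\log|K|$.

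\smallskip
\noindent\emph{Proof of Claim:} Let $w_n$ be a uniformly random element of $Z_n$. The cycles in a ball of radius $k$ are generated by closed paths of length at most $\ell$, so $w_n$ restricts to a gradient on each such ball. Every gradient on the ball arises in this way, since $Z_n$ contains the gradients of all functions on $D_n$. Restriction is a homomorphism, so the restriction of $w_n$ is a uniformly random gradient. This is also the law of $w$ on a ball in $[x]$ under $\nu_x$. Hence the ball of radius $k$ around a uniform point of $D_n$, labeled by $(\lambda_n,w_n)$, converges in distribution to the corresponding labeled ball in $Y_K$.

Apply the local rule defining $\alpha_0$ at each $v\in D_n$, and call the result $\alpha_n(v)$. By subadditivity and concavity of entropy,
$$\frac{\sH(\alpha_n)}{|D_n|}\leq\frac1{|D_n|}\sum_{v\in D_n}\sH(\alpha_n(v))\leq\sH(\alpha_0\mid\lambda\circ\pi)+o(1).$$
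The function of \eqref{eqn:decode} predicts $w_n(v)\in K^r$ from $\alpha_n$. For large $n$ its probability of error, averaged over $v$, is less than $\epsilon$. Fano's inequality and concavity give
$$\frac{\sH(w_n\mid\alpha_n)}{|D_n|}\leq\sH(\epsilon,1-\epsilon)+\epsilon r\log|K|.$$
The claim follows, because $\log|Z_n|=\sH(w_n)\leq\sH(\alpha_n)+\sH(w_n\mid\alpha_n)$. $\blacksquare$

\medskip
\noindent\underline{Claim:} $\displaystyle\liminf_{n\to\infty}\frac{\log|Z_n|}{|D_n|}\geq\dim\cA_\ell\cdot\log|K|$.

\smallskip
\noindent\emph{Proof of Claim:} Let $A_n$ be the integer matrix of the equations defining $Z_n$, with one row for each point of $D_n$ and each word of length at most $\ell$ fixing that point. Its Smith normal form shows that $\log|Z_n|\geq\dim_{\mathbb{Q}}\ker(A_n)\cdot\log|K|$.

The matrices $A_n^*A_n$ have norms bounded by some $c\geq1$. Let $\sigma_n$ be their eigenvalue counting measures, divided by $|D_n|$. The moments of $\sigma_n$ are determined by the statistics of balls, so $\sigma_n$ converges weakly to the spectral measure $\sigma$ of the corresponding operator over $R$. We have $\sigma(\{0\})=\dim\cA_\ell$. The product of the non-zero eigenvalues of $A_n^*A_n$ is a positive integer, and hence $\sigma_n((0,\eta))\leq r\log c/\log(1/\eta)$ for $0<\eta<1$. Since $[0,\eta)$ is open in $[0,c]$, we get
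$$\liminf_{n\to\infty}\sigma_n(\{0\})\geq\dim\cA_\ell-\frac{r\log c}{\log(1/\eta)}.$$
Letting $\eta\to0$ proves the claim. $\blacksquare$

\medskip
By \eqref{eqn:betti} we have $\dim\cA_\ell\geq1+\bb(R)$. Compare the two claims, let $\epsilon\to0$, and take the infimum over $\alpha$.
\end{proof}

\begin{thm}[The first $\ell^2$-Betti number is an entropy]\label{thm:relation}
Let $R$ be an ergodic aperiodic \pmp\ equivalence relation of finite cost. Then
$$\limsup_{N\to\infty}\frac{\rh(Y_{\Z/N\Z}\mid X)}{\log N}\leq 1+\bb(R).$$
If $R$ is sofic, then
$$1+\bb(R)=\inf_{K}\frac{\rh(Y_K\mid X)}{\log|K|}=\lim_{N\to\infty}\frac{\rh(Y_{\Z/N\Z}\mid X)}{\log N},$$
where $K$ ranges over the non-trivial finite abelian groups.
\end{thm}

\begin{proof}
For each $\ell$, Proposition \ref{prop:code} gives
$$\rh(Y_{\Z/N\Z}\mid X)\leq\dim\cA_\ell\cdot\log N+\sum_{a\in\cA_\ell}\log\|a\|.$$
The last sum does not depend on $N$, so the upper limit is at most $\dim\cA_\ell$. By \eqref{eqn:betti}, this dimension decreases to $1+\bb(R)$ as $\ell\to\infty$. The second assertion follows from the first and Proposition \ref{prop:lower}.
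\end{proof}

\begin{cor}\label{cor:sofic}
Let $G$ be an infinite finitely generated sofic group. Then
$$\lim_{N\to\infty}\frac{\rh\bigl(G\acts (\Z/N\Z)^G/(\Z/N\Z)\bigr)}{\log N}=1+\bb(G).$$
Moreover, both middle terms of \eqref{eqn:GS} converge to $1+\bb(G)$ as the characteristic of $\KK$ tends to infinity, uniformly in $\Sigma$.
\end{cor}

\begin{proof}
Let $R$ be the orbit relation of a non-trivial Bernoulli shift $G\acts X$. It is sofic, $\bb(R)=\bb(G)$, and $Y_K$ is isomorphic over $X$ to $X\times(K^G/K)$. A generating function for $K^G/K$ is generating over $X$ on this product, with the same entropy. So Proposition \ref{prop:lower} gives
$$\rh(G\acts K^G/K)\geq(1+\bb(G))\log|K|$$
for every $K$. Together with Theorem \ref{thm:upper}, this proves the first assertion. A field of characteristic $p$ has $d(\KK)=\log|\KK|/\log p$, so the second assertion follows from Theorem \ref{thm:upper} and \eqref{eqn:GS}.
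\end{proof}

\begin{rem}
If the sofic group $G=\langle S\mid T\rangle$ is finitely presented, the conclusion is sharper. For every prime field $\KK$ and every $\Sigma$, the sofic entropy and the Rokhlin entropy of $\KK^G/\KK$ both lie in the interval of length $\sum_{t\in T}\log|t|$ whose left endpoint is $(1+\bb(G))\log|\KK|$.
\end{rem}

\section{Yuzvinsky's addition formula and \texorpdfstring{$\ell^2$}{L2}-Betti numbers}\label{sec:yuz}

Here we use two results of \cite{GS} about a sofic group $G$. First, for every finite field $\KK$ and every matrix $M$ over $\Z[G]$,
\begin{equation}\label{eqn:GSdim}
\toph(G\acts\ker(M^\KK))\geq\dim_G\ker(M^{(2)})\cdot\log|\KK|
\end{equation}
\cite[Lemma 4.9]{GS}. Second, if $G$ acts by automorphisms on a profinite group whose homoclinic points are dense, then the topological sofic entropy equals the sofic entropy of Haar measure \cite[Theorem 8.2]{GS}. The second result applies to every continuous equivariant homomorphic image of $(\KK^r)^G$.

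\begin{thm}[The defect in the Yuzvinsky formula]\label{thm:yuz}
Let $n\geq1$, and let $G$ be an infinite sofic group acting freely and cocompactly on an $n$-connected simplicial complex $L$. There is a constant $C$ such that, for every finite field $\KK$ of characteristic $p$, the coboundary map $\delta^n:C^{n-1}(L,\KK)\to C^n(L,\KK)$ satisfies
$$0\leq\frac{\rh(\ker\delta^n)+\rh(\Img\,\delta^n)-\rh(C^{n-1}(L,\KK))}{\log|\KK|}-\beta^n_{(2)}(G)\leq\frac{C}{\log p}.$$
\end{thm}

\begin{proof}
For $0\leq j\leq n$, let $Z^j=\ker\delta^{j+1}$ be the group of $j$-cocycles with coefficients in $\KK$, and let $d_j$ be the $G$-dimension of the space of square-summable $j$-cocycles. We will show that
\begin{equation}\label{eqn:Zj}
d_j\log|\KK|\leq\rh(Z^j)\leq d_j\log|\KK|+C_j\,d(\KK),
\end{equation}
where $C_j$ does not depend on $\KK$.

If $j=0$, or if $L$ has no $j$-simplices, then $G$ acts trivially on $Z^j$ and $d_j=0$, so \eqref{eqn:Zj} holds. Otherwise $Z^j=\Img\,\delta^j$, since $L$ is $n$-connected. This is a homomorphic image of the Bernoulli shift $C^{j-1}(L,\KK)$, so it is ergodic and has dense homoclinic points. It is also the kernel of $\delta^{j+1}$, which is convolution by a matrix over $\Z[G]$ not depending on $\KK$. Since Rokhlin entropy is at least sofic entropy, the two quoted results give the lower bound in \eqref{eqn:Zj}.

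The upper bound follows from Theorem \ref{thm:subshift} once we know that the action on $Z^j$ is essentially free. Fix $g\neq1_G$. The complex $L$ is locally finite and has infinitely many $j$-simplices. So there are oriented $j$-simplices $\tau_1,\tau_2,\dots$ for which the sets $\tau_i\cup g\tau_i$ are pairwise disjoint. As $\tau_i$ and $g\tau_i$ are distinct simplices, the chain $\partial\tau_i-\partial(g\tau_i)$ has a coefficient equal to $\pm1$. If $g$ fixes $\delta^j\phi$, then $\phi$ vanishes on all these chains. For a Haar-random $\phi\in C^{j-1}(L,\KK)$, these are infinitely many independent events, each of probability $1/|\KK|$. Thus the fixed set of $g$ is null, and \eqref{eqn:Zj} is proved.

Let $c$ be the number of orbits of $(n-1)$-simplices. Then $\rh(C^{n-1}(L,\KK))=c\log|\KK|$, because $G$ is sofic \cite{B10}. By rank-nullity, $\beta^n_{(2)}(G)=d_n-(c-d_{n-1})$. Finally $\ker\delta^n=Z^{n-1}$ and $\Img\,\delta^n=Z^n$. Adding the cases $j=n-1$ and $j=n$ of \eqref{eqn:Zj} proves the theorem, with $C=C_{n-1}+C_n$.
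\end{proof}

\section{Discussion}\label{sec:disc}

A set of edges connects almost every class exactly when every cocycle is determined by its values on that set. The sampling theorem, applied to the equations \eqref{eqn:betti}, gives the same conclusion with the quantifiers exchanged. For each bounded stationary real cocycle, there is a set of edges of measure at most $1+\bb(R)+\epsilon$ which determines it almost surely. Entropy sees only this weaker property. The example of \cite{OAI} shows that the two properties can lead to different numbers for a given relation. The problem of cost versus first $\ell^2$-Betti number for groups asks whether the difference can always be removed by changing the action.

The lower bound in Corollary \ref{cor:sofic} requires that Rokhlin entropy be non-degenerate for $G$. Seward \cite{S19b} proved that if some Bernoulli shift over $G$ has Rokhlin entropy less than its finite base entropy, then the finite Rokhlin entropies of the free ergodic actions of $G$ are uniformly bounded. For such a group the limit in Corollary \ref{cor:sofic} is $0$. We do not know whether this is the only obstruction.

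\begin{question}
Let $G$ be infinite and finitely generated, and suppose that every Bernoulli shift over $G$ has Rokhlin entropy equal to its base entropy. Is $\rh(G\acts K^G/K)\geq(1+\bb(G))\log|K|$ for all finite abelian $K$?
\end{question}

By Theorem \ref{thm:upper}, a positive answer would determine the limit for every infinite finitely generated group.

\end{document}
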